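\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\p}{\partial}
\newcommand{\lr}[1]{\langle #1 \rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rad}{\mathrm{rad}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Asymptotic behavior of large solutions of the Maxwell-Klein-Gordon system with small mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known decay rates for the Cauchy problem for the massive Maxwell-Klein-Gordon system in three space dimensions require the scalar field to be small. We show that every smooth datum which is compactly supported, apart from its Coulomb tail, gives a solution that decays at the linear rate, provided the mass is below a threshold depending on the datum. The size and the charge are arbitrary and no symmetry is assumed. We also find the asymptotics. The scalar field separates into particles and antiparticles at time like infinity, and the Maxwell field is the sum of their Coulomb field and a free wave. Finally we show that the limits of large time and of zero mass commute: the particle and antiparticle amplitudes converge to the positive and negative frequency parts of the radiation field of the massless solution.
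\end{abstract}

\section{Introduction}\label{sec:intro}

A charged scalar field $\phi:\RR^{1+3}\to\CC$ of mass $m\ge0$ and its electromagnetic potential $A_\alpha:\RR^{1+3}\to\RR$ satisfy the Maxwell-Klein-Gordon system
\begin{equation}\label{eq:mkg}
\begin{split}
D^\alpha D_\alpha\phi&=m^2\phi,\\
\p^\beta F_{\alpha\beta}&=\Im(\phi\overline{D_\alpha\phi}).
\end{split}
\end{equation}
Here $D_\alpha=\p_\alpha+iA_\alpha$, $F=dA$, $x^0=t$, $r=|x|$, and the metric is $\operatorname{diag}(-1,1,1,1)$. The system is invariant under the gauge transformations $(\phi,A)\mapsto(e^{-i\theta}\phi,A+d\theta)$.

We prescribe data at $t=2$,
\[
\phi=\phi_0,\qquad D_t\phi=\phi_1,\qquad A_j=\mathbf A_j,\qquad F_{0j}=\mathbf E_j,
\]
and let $\mathbf q=\int\Im(\phi_0\overline{\phi_1})\,dx$ be the charge. We call the data \emph{admissible} if they are smooth, satisfy the constraint $\dv\mathbf E=\Im(\phi_0\overline{\phi_1})$, and
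\begin{equation}\label{eq:data}
\phi_0=\phi_1=0,\qquad \mathbf A=0,\qquad \mathbf E=\frac{\mathbf q\,x}{4\pi|x|^3}\qquad\text{for }|x|\ge1.
\end{equation}
Any smooth $\phi_0,\phi_1,\mathbf A$ with compact support in the open unit ball can be completed to admissible data. Translation and scaling reduce any other ball to the unit ball. For every $m\ge0$ admissible data have a global smooth solution \cite{EM82a,EM82b}. In the region $t\ge2$, $t-r\le1$ the scalar field vanishes and $F$ is the Coulomb field.

Inside the forward light cone we use hyperbolic coordinates
\[
(t,x)=\tau\xi,\qquad \tau=\sqrt{t^2-r^2}=e^s,\qquad \xi=(\cosh y,\ \omega\sinh y),\qquad y\ge0,\quad\omega\in\mathbb S^2.
\]
Thus $\xi$ lies in hyperbolic space $\HH$, with metric $h=dy^2+\sinh^2y\,d\omega^2$, and $u=t-r=e^{s-y}$. We write
\[
F=ds\wedge E+B,
\]
where $E$ and $B$ are a one-form and a two-form on $\HH$ depending on $s$. From now on $\nabla$, $\Delta$, $\dv$, the codifferential $\delta$, and the spaces $H^k$, $W^{k,\infty}$ refer to $\HH$ unless we say otherwise.

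\subsection{Results}
The massless system is well understood. Lindblad-Sterbenz \cite{LS06} proved decay for small data with charge. Candy-Kauffman-Lindblad \cite{CKL19} found the asymptotics of these solutions at null and time like infinity, and He \cite{H21} solved the scattering problem from infinity. Decay for large data was proved by Yang-Yu \cite{YY19} and Wei-Yang-Yu \cite{WYY22}.

The large data results rely on conformal invariance, which a mass destroys. For $m>0$, decay for small data is due to Psarelli \cite{P99} and Klainerman-Wang-Yang \cite{KWY20}, and the asymptotics to Chen \cite{C25}. Fang-Wang-Yang \cite{FWY21} allow a large Maxwell field, but their scalar field is still small. Estimates that are uniform as $m\to0$ were obtained by Dong \cite{D23} for small solutions of other Klein-Gordon systems.

Here both fields are large. For each admissible datum we determine the behavior of the solution for all sufficiently small masses, and we relate it to the massless asymptotics of the kind found in \cite{CKL19}.

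\subsubsection{Decay for large data}
\begin{Theorem}\label{thm:decay}
For all admissible data there is $m_0>0$ with the following property. If $0<m\le m_0$, then for $t\ge2$ and every $N\ge0$ the solution of \eqref{eq:mkg} satisfies
\begin{equation}\label{eq:decay}
|\phi|\lesssim_{m,N} t^{-3/2}\Big(\frac{1+|t-r|}{t}\Big)^N,\qquad
|F_{\alpha\beta}|\lesssim_m \frac1{t\,(1+|t-r|)}.
\end{equation}
Moreover $|\phi|\le C\tau^{-1}(1+m\tau)^{-1/2}$ for $\tau\ge2$, with $C$ independent of $m$.
\end{Theorem}

The rescaled fields $m^{-1}\phi(\cdot/m)$, $m^{-1}A(\cdot/m)$ solve \eqref{eq:mkg} with mass one. So Theorem \ref{thm:decay} can also be read as a high energy result for a fixed mass: data of arbitrary shape disperse once they are concentrated well below the Compton length. The rescaling preserves the charge and the critical norm $\|\phi_0\|_{\dot H^{1/2}(\RR^3)}$, and it increases the energy. It therefore does not lead to small data.

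\subsubsection{Asymptotics of the scalar field and the Maxwell field}
\begin{Theorem}\label{thm:asymp}
Let $0<m\le m_0$. There is a gauge with $x^\alpha A_\alpha=0$ on $\{\tau\ge2,\ u\ge1\}$, and there are smooth functions $\Phi_\pm$ on $\HH$, which are $O(e^{-Ny})$ for every $N$ together with all their derivatives, such that for $\tau\ge2$
\begin{equation}\label{eq:asphi}
\Big|\phi(\tau\xi)-m^{-1/2}\tau^{-3/2}\big(\Phi_+(\xi)e^{im\tau}+\Phi_-(\xi)e^{-im\tau}\big)\Big|\lesssim_{m,N}\tau^{-5/2}(\log\tau)^4e^{-Ny}.
\end{equation}
We have $\int_\HH(|\Phi_-|^2-|\Phi_+|^2)=\mathbf q$. Let $U\in H^2$ solve
\[
\Delta U=|\Phi_-|^2-|\Phi_+|^2.
\]
Then there is a solution $(E^\rad,B^\rad)$ of the source free Maxwell equations in the light cone such that for every $k$
\begin{equation}\label{eq:asF}
\|E-dU-E^\rad\|_{H^k}+\|B-B^\rad\|_{H^k}\lesssim_{m,k}\tau^{-1}(\log\tau)^2.
\end{equation}
\end{Theorem}

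\begin{Remark}
The field $ds\wedge dU$ is the superposition of the Coulomb fields of the outgoing charges. In our gauge it contributes a term $(\log\tau)\,dU$ to the potential. The gauge transformation with $\theta=-U\log\tau$ removes this term and multiplies $\phi$ by $e^{iU\log\tau}$. This is the usual logarithmic phase correction, compare \cite{CKL19,C25}.
\end{Remark}

\subsubsection{The massless limit}
Let $(\phi^0,A^0)$ be the solution with the same data and $m=0$. In the gauge constructed in Section \ref{sec:massless} it has a radiation field
\[
\Psi(u,\omega)=\lim_{r\to\infty}r\phi^0(u+r,r\omega),\qquad\text{and we put}\qquad
\widehat\Psi(\lambda,\omega)=\int e^{-i\lambda u}\Psi(u,\omega)\,du,\quad\lambda\ne0.
\]
The function $\Psi$ plays the role of $\Phi_0$ in \cite{CKL19}, with the logarithmic phase absorbed by the gauge. The massless Maxwell field also satisfies \eqref{eq:asF}, with $U=0$ and a free field $(E^\rad_0,B_0^\rad)$.

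\begin{Theorem}\label{thm:limit}
Put $\lambda=\frac12me^y$. As $m\to0$, the asymptotic data of Theorem \ref{thm:asymp} satisfy
\begin{equation}\label{eq:limit}
\int_0^\infty\!\!\int_{\mathbb S^2}\Big|\sinh y\ \Phi_\pm(y,\omega)-\frac{e^{\pm i\pi/4}}{\sqrt{2\pi}}\,\lambda\,\widehat\Psi(\pm\lambda,\omega)\Big|^2d\omega\,dy\longrightarrow0
\end{equation}
and
\begin{equation}\label{eq:limitF}
\sup_s\big(\|E^\rad-E^\rad_0\|_{H^3}+\|B^\rad-B^\rad_0\|_{H^3}\big)+\|U\|_{H^4}\longrightarrow0.
\end{equation}
\end{Theorem}

Thus a massless wave of frequency $\lambda$ turns into particles of rapidity $\log(2\lambda/m)$. In particular
\[
\|\Phi_\pm\|_{L^2}^2\longrightarrow\frac1{2\pi}\int_0^\infty\!\!\int_{\mathbb S^2}\lambda\,|\widehat\Psi(\pm\lambda,\omega)|^2\,d\omega\,d\lambda .
\]
We show in Section \ref{sec:massless} that $\Psi\not\equiv0$ unless $\phi_0=\phi_1=0$. So in every other case the rate $t^{-3/2}$ is attained when $m$ is small.

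\begin{Remark}
We do not settle the large data problem for all masses. The threshold $m_0$ depends on the data and is not explicit, and the support condition \eqref{eq:data} is used in an essential way.
\end{Remark}

\subsection{Outline of paper}
In Section \ref{sec:system} we write the system on $\RR\times\HH$, identify the two asymptotic systems, and describe the proof. Section \ref{sec:massless} treats the massless solution and fixes the gauge. In Section \ref{sec:transition} we follow the massive solution until $m\tau$ is large, and in Section \ref{sec:global} we prove global bounds. Theorems \ref{thm:decay} and \ref{thm:asymp} are proved in Sections \ref{sec:phi} and \ref{sec:F}, and Theorem \ref{thm:limit} in Section \ref{sec:limit}. The linear estimates are collected in the appendix, Section \ref{sec:appendix}.

Implicit constants may depend on the data and on the number of derivatives. Dependence on $m$, or on the parameter $T$ below, is shown by a subscript. We assume $m\le1/2$ throughout.

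\section{The asymptotic systems}\label{sec:system}

\subsection{The equations on hyperbolic space}
The Minkowski metric equals $\tau^2(-ds^2+h)$. Put
\[
\psi=\tau\phi,\qquad \mu=m\tau=me^s,\qquad s_0=\log2 .
\]
Since $\Box=\tau^{-2}(-\p_s^2-2\p_s+\Delta)$ and Maxwell's equations are conformally invariant, \eqref{eq:mkg} becomes
\begin{equation}\label{eq:conf}
(-D_s^2+\Delta_A+1)\psi=\mu^2\psi,\qquad \p_sE+\delta B=j,\qquad \p_sB=dE,\qquad \dv E=\rho .
\end{equation}
Here $\nabla_A=\nabla+iA$ is the part of $D$ tangent to $\HH$, $\Delta_A$ is its Laplacian, and
\[
\rho=\Im(\psi\overline{D_s\psi}),\qquad j=\Im(\psi\overline{\nabla_A\psi}).
\]
The Coulomb field is $E=\mathbf q\,(4\pi\sinh^2y)^{-1}dy$, $B=0$. On each slice $s\ge s_0$, the scalar field is supported in the ball $y\le s$ and the Maxwell field is the Coulomb field outside this ball.

We will use a gauge with $A(\p_s)=x^\alpha A_\alpha=0$. Then $A$ is a one-form on $\HH$, $E=\p_sA$, $B=dA$, and the scalar equation reads
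\begin{equation}\label{eq:psi}
P\psi=\mu^2\psi-V_A\psi,\qquad P=-\p_s^2+\Delta+1,\qquad V_A=2iA\cdot\nabla+i\dv A-|A|^2 .
\end{equation}

\subsection{The asymptotic system at time like infinity}
For $\mu\ge1$ we use $\mu$ as time variable and set $w=\mu^{1/2}\psi$. Then
\begin{equation}\label{eq:w}
\p_\mu^2w+w=\mu^{-2}\big(\Delta_A+\tfrac34\big)w,\qquad
\rho=\Im(w\overline{\p_\mu w}),\qquad j=\mu^{-1}\Im(w\overline{\nabla_Aw}).
\end{equation}
The asymptotic system is $\p_\mu^2w+w=0$, together with Maxwell's equations with a static charge density. It makes $A$ grow like $\log\mu$. Since $A$ enters the equation for $w$ with the integrable factor $\mu^{-2}$, this growth is harmless at late times whatever the size of $w$.

\subsection{The asymptotic system in the transition region}
When $\mu\sim1$ the mass cannot be neglected and no factor in the equations is small. At that time, however, the solution is concentrated in a shell at distance $\log(1/m)$ from the origin of $\HH$. The shell has volume about $m^{-2}$, so the solution is small pointwise although it is large in $L^2$. Dropping nonlinear terms and angular derivatives, we find for $g=\psi\sinh y$ the equation
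\begin{equation}\label{eq:g}
-\p_s^2g+\p_y^2g=\mu^2g .
\end{equation}
In the variables $\mu$ and $z=y+\log m$ it does not contain $m$. It is solved by Bessel functions, and this produces the Fourier transform in \eqref{eq:limit}.

\subsection{Key steps in the proof}\

\textbf{Step 1:} By conformal inversion, the massless solution is $O(e^{-s})$ pointwise and bounded in $H^k$, in a suitable gauge. The conformal method goes back to \cite{CC81,C86}, and is used for charged solutions in \cite{YY19}. The gauge is that of Cronstr\"om \cite{C80}, centered at time like infinity.

\textbf{Step 2:} We compare the massive and massless solutions for $\mu\le T$, where $T$ is any fixed number. The difference is not small. But it equals a linear correction $\chi$, which is small pointwise, plus a remainder which is small in $H^k$. The interval has length about $\log(1/m)$ in $s$. The estimates close because the forcing $\mu^2=m^2e^{2s}$ grows faster than the linearized flow.

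\textbf{Step 3:} For $\mu\ge1$ we prove an energy estimate for \eqref{eq:w} which tolerates growth $\mu^{1/4}$ of the potential. The potential in fact grows at most like $(\log\mu)^2$, with a constant independent of $T$. This closes a bootstrap argument from $\mu=T$ on, and Step 2 covers $1\le\mu\le T$.

\textbf{Step 4:} The asymptotics follow by integrating \eqref{eq:w} along rays. This use of hyperboloids and an ordinary differential equation is due to Klainerman \cite{K85}. The estimates of Step 3 are uniform in $m$, which allows us to exchange the two limits.

\section{The massless solution and the choice of gauge}\label{sec:massless}

The only nonlinear result that we quote is the following.

\begin{Theorem}[Eardley-Moncrief \cite{EM82a,EM82b}]\label{thm:EM}
Let $m\ge0$. Suppose that $\phi_0,\phi_1,\mathbf A,\mathbf E$ belong to $H^k(\RR^3)$ for all $k$ and satisfy the constraint. Then \eqref{eq:mkg} has a unique global smooth solution with these data in the gauge $A_0=0$, continuous in time with values in every $H^k(\RR^3)$.
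\end{Theorem}

We also use two standard consequences of the local theory in this gauge. Solutions are unique in domains of dependence. On a compact time interval, they depend Lipschitz continuously on $m^2$ in every $H^k(\RR^3)$.

Let $\mc U=\{\tau\ge2,\ u\ge2/3\}$. Fix a smooth function $\zeta$ with $\zeta(u)=1$ for $u\ge5/6$ and $\zeta(u)=0$ for $u\le3/4$.

\begin{Proposition}\label{prop:massless}
The massless solution has a gauge on $\mc U$ in which $A^0(\p_s)=0$ and the following hold. With $\psi^0=\tau\phi^0$ and $\mc A=\zeta(u)A^0$, for all $k$ and $i=0,1$,
\begin{equation}\label{eq:bg}
\|\p_s^i\psi^0\|_{W^{k,\infty}}+\|\p_s^i\mc A\|_{W^{k,\infty}}\lesssim e^{-s},\qquad
\|\p_s^i\psi^0\|_{H^k}+\|\p_s^i\mc A\|_{H^k}\lesssim1 .
\end{equation}
There is a smooth function $\Psi(u,\omega)$, vanishing for $u\le1$, all of whose derivatives with respect to $\log u$ and $\omega$ are $O(1/u)$, such that
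\begin{equation}\label{eq:radfield}
\big|\p_s^i\big(\psi^0\sinh y-\Psi(e^{s-y},\omega)\big)\big|\lesssim e^{-s-y},\qquad i=0,1 .
\end{equation}
\end{Proposition}

\begin{proof}
Let $\tilde x=(t,x)/\tau^2=e^{-s}\xi$, with time and radius $\tilde t,\tilde r$ given by $\tilde t\pm\tilde r=e^{-s\pm y}$. This inversion of the cone is the reflection $s\mapsto-s$, an isometry of $-ds^2+h$. By \eqref{eq:conf} with $m=0$, the function $\tilde\phi=e^s\psi^0$ and the transported potential $\tilde A$ solve the massless system in the variables $\tilde x$.

The ball $\{\tilde t=1,\ \tilde r<1\}$ is the image of the hyperboloid $t=\frac12+(\frac14+r^2)^{1/2}$, on which $u\to\frac12$ as $r\to\infty$. Near the boundary of the ball we therefore have $\tilde\phi=0$, and $\tilde F$ is the Coulomb field of charge $-\mathbf q$. This collar is simply connected and has no magnetic field, so after a gauge transformation the spatial potential vanishes on it. Extend the data to $\tilde r\ge1$ by the Coulomb field and apply Theorem \ref{thm:EM}. We obtain a smooth solution $(\tilde\phi,\tilde A)$ on $\RR^{1+3}$ which agrees, up to gauge, with the inverted solution in the domain of dependence $\{\tilde r<\tilde t\le1\}$. This set contains the image of $\mc U$, where $2\tilde t=u^{-1}+(t+r)^{-1}\le2$.

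Now choose the gauge
\[
\tilde A_\alpha=\tilde x^\beta G_{\beta\alpha}(\tilde x),\qquad G_{\beta\alpha}(\tilde x)=\int_0^1\sigma\,\tilde F_{\beta\alpha}(\sigma\tilde x)\,d\sigma .
\]
The functions $G_{\beta\alpha}$ are smooth and antisymmetric in $\alpha,\beta$. Hence $A^0(\p_s)=0$, and on $\mc U$
\[
\psi^0=e^{-s}\tilde\phi(e^{-s}\xi),\qquad
A^0=\tfrac12e^{-2s}G_{\beta\alpha}(e^{-s}\xi)K^{\beta\alpha},\qquad K^{\beta\alpha}=\xi^\beta d\xi^\alpha-\xi^\alpha d\xi^\beta .
\]
We have $|\xi^\alpha|+|\nabla\xi^\alpha|\lesssim e^y$ and $\nabla^2\xi^\alpha=\xi^\alpha h$. Since $y\le s+1$ on $\mc U$, all derivatives of $e^{-s}\xi^\alpha$ in $s$ and $\xi$ are bounded there. So are the derivatives of $\tilde\phi(e^{-s}\xi)$, $G(e^{-s}\xi)$ and $\zeta(u)$. Next,
\[
K^{0i}=\omega^i\,dy+\cosh y\sinh y\,d\omega^i,\qquad K^{il}=\sinh^2y\,(\omega^id\omega^l-\omega^ld\omega^i),
\]
and $|d\omega^i|\le1/\sinh y$. It follows that $|K|+|dK|\lesssim e^y$. These are Killing forms, so $\nabla K$ is antisymmetric and $\nabla^2K$ is a parallel linear expression in $K$. Thus $|\nabla^kK|\lesssim e^y$ for all $k$. This proves the first bound in \eqref{eq:bg}. The second follows because the ball $y\le s+1$ has volume $O(e^{2s})$.

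Finally let $p=e^{y-s}=1/u$ and $p'=e^{-s-y}$. Then $\psi^0\sinh y=f(p,p',\omega)$, where
\[
f(p,p',\omega)=\tfrac12(p-p')\,\tilde\phi\big(\tfrac12(p+p'),\tfrac12(p-p')\omega\big)
\]
is smooth. By continuity $f(p,0,\omega)=0$ for $1\le p\le3/2$. Put $\Psi(u,\omega)=f(1/u,0,\omega)$ for $u\ge1$, and $\Psi=0$ for $u\le1$. The remaining claims follow, since $\p_s=-p\p_p-p'\p_{p'}$.
\end{proof}

If $\Psi\equiv0$, then $\tilde\phi$ vanishes on the cone $\tilde r=\tilde t\le3/4$. The energy estimate for the linear equation $D^\alpha D_\alpha\tilde\phi=0$ then gives $\tilde\phi=0$ for $\tilde r\le\tilde t\le3/4$. This set contains the image of $\{t\ge2,\ u\ge1\}$, so $\phi_0=\phi_1=0$, as claimed in the introduction.

The massless currents satisfy, by \eqref{eq:bg},
\begin{equation}\label{eq:j0}
\|j^0\|_{H^k}+\|\rho^0\|_{H^k}\lesssim e^{-s}.
\end{equation}
For a function $f$ and a one-form $a$ on $\HH$, depending on $s$, we use the norms
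\[
\|f\|_{(k)}=\|f\|_{H^{k+1}}+\|\p_sf\|_{H^k},\qquad
[a]_k=\|a\|_{H^k}+\|\p_sa\|_{H^k}+\|da\|_{H^k}+\|\dv a\|_{H^k}.
\]

\begin{Lemma}\label{lem:gauge}
The solution with mass $m$ has a gauge on $\mc U$ in which $A(\p_s)=0$, the difference $a=A-A^0$ vanishes for $u\le1$, and
\begin{equation}\label{eq:init}
\|\psi-\psi^0\|_{(k)}+[a]_k\lesssim m^2\qquad\text{at }s=s_0 .
\end{equation}
\end{Lemma}

\begin{proof}
In the gauge $A_0=0$ the two solutions coincide for $t\ge2$, $u\le1$. They differ by $O(m^2)$, with all derivatives, for $2\le t\le3$. Apply to both the gauge transformation that brings the massless solution into the gauge of Proposition \ref{prop:massless}. Then apply to the massive solution the transformation with
\[
\theta(s,\xi)=-\int_{s_0}^s(A-A^0)(\p_s)\,ds',
\]
where $A-A^0$ is extended by zero to $u\le1$. As $u$ increases with $s$, we have $\theta=0$ for $u\le1$. The set $\{s=s_0,\ u\ge1\}$ is compact and lies in $2\le t\le5/2$, which gives \eqref{eq:init}.
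\end{proof}

We use this gauge from now on, and extend $a$ by zero. Since $\psi$ vanishes for $u\le1$, neither the scalar equation nor the currents change if the potential is replaced by $\mc A+a$. We therefore \emph{write $A=\mc A+a$}, which is compactly supported on each slice. The letters $E,B$ still denote the true Maxwell field. We have $\p_sa=E-E^0$ and $da=B-B^0$ everywhere, so
\begin{equation}\label{eq:a}
\p_s^2a+\delta da=j-j^0,\qquad \p_s\dv a=\rho-\rho^0 .
\end{equation}

\section{Estimates in the transition region}\label{sec:transition}

Let $\chi$ solve the linear problem
\begin{equation}\label{eq:chi}
P\chi=\mu^2(\psi^0+\chi),\qquad \chi=\p_s\chi=0\quad\text{at }s=s_0,
\end{equation}
and define $\nu$ by $\psi=\psi^0+\chi+\nu$. In this section $T\ge1$ is fixed and $s_0\le s\le\log(T/m)$, so that $\int\mu^2ds\le T^2/2$. We will repeatedly use
\begin{equation}\label{eq:weight}
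1+s-s'\lesssim\big(\mu(s)/\mu(s')\big)^{1/2},\qquad s'\le s .
\end{equation}

\begin{Lemma}\label{lem:chi}
For all $k$ we have $\|\chi\|_{(k)}\lesssim_T\mu^2$. Moreover $\|\chi\|_{W^{4,\infty}}\lesssim_Tm^{1/4}$.
\end{Lemma}

\begin{proof}
By \eqref{eq:lin}, \eqref{eq:weight} and \eqref{eq:bg},
\[
\mu^{-1/2}\|\chi\|_{(k)}\lesssim\mu^{3/2}+\int_{s_0}^s\mu^2\cdot\mu^{-1/2}\|\chi\|_{(k)}\,ds' .
\]
Gronwall's inequality gives the first bound. By \eqref{eq:kirch} and the pointwise bound in \eqref{eq:bg},
\[
e^{-s}\|\chi\|_{L^\infty}\lesssim m^2s+\int_{s_0}^s\mu^2e^{-s'}\|\chi\|_{L^\infty}\,ds' .
\]
Hence $\|\chi\|_{L^\infty}\lesssim_Tm^2se^s\le mT\log(T/m)\lesssim_Tm^{1/2}$. The first bound gives $\|\chi\|_{W^{8,\infty}}\lesssim_T1$, and we conclude by interpolation, see \eqref{eq:sob}.
\end{proof}

\begin{Proposition}\label{prop:transition}
If $m$ is sufficiently small, depending on $T$ and the data, then for $\mu\le T$
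\[
\|\nu\|_{(4)}+[a]_4\lesssim_Tm^{1/4}\mu^{1/2}.
\]
\end{Proposition}

\begin{proof}
Let $Z=\|\nu\|_{(4)}+[a]_4$. By \eqref{eq:init}, $Z(s_0)\lesssim m^2$. Consider an interval starting at $s_0$ on which
\begin{equation}\label{eq:boot1}
Z\le(\mu/T)^{1/2}.
\end{equation}
On it $Z\le1$ and $\int Z\,ds\le2$. Subtracting \eqref{eq:chi} and the massless equation from \eqref{eq:psi} gives
\[
P\nu=\mu^2\nu-V_{\mc A}(\chi+\nu)-\big(2ia\cdot\nabla+i\dv a-(2\mc A+a)\cdot a\big)(\psi^0+\chi+\nu).
\]
We estimate $\psi^0$ and $\mc A$ in $W^{5,\infty}$, and use Lemma \ref{lem:chi} and the fact that $H^4$ is an algebra. This gives
\[
\|P\nu\|_{H^4}\lesssim_T(e^{-s}+\mu^2+Z)Z+\mu^2e^{-s}.
\]
Next substitute $\psi=\psi^0+\chi+\nu$ and $A=\mc A+a$ in
\[
j=\Im(\psi\nabla\overline\psi)-A|\psi|^2,\qquad \rho=\Im(\psi\,\p_s\overline\psi).
\]
The terms of $j-j^0$ and $\rho-\rho^0$ are of three kinds, with the following bounds in $H^4$.
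\begin{itemize}
\item Terms that contain $a$ or $\nu$ are $O_T\big((e^{-s}+\mu^2+Z)Z\big)$.
\item The other terms that contain $\psi^0$ or $\mc A$ also contain $\chi$, and are $O_T(\mu^2e^{-s})$.
\item The terms $\Im(\chi\nabla\overline\chi)$ and $\Im(\chi\p_s\overline\chi)$ are bounded by $C\|\chi\|_{W^{4,\infty}}\|\chi\|_{(4)}\lesssim_Tm^{1/4}\mu^2$.
\end{itemize}
Apply \eqref{eq:lin} to $\nu$ and \eqref{eq:lina} to \eqref{eq:a}. By \eqref{eq:weight}, the function $W=\mu^{-1/2}Z$ satisfies
\[
W(s)\lesssim_Tm^{3/2}+\int_{s_0}^s(e^{-s'}+\mu^2+Z)W\,ds'+\int_{s_0}^s\mu^{3/2}(e^{-s'}+m^{1/4})\,ds' .
\]
As $e^{-s}=m/\mu$, the last integral is $O_T(m^{1/4})$. The coefficient of $W$ has integral $O_T(1)$. Hence $W\lesssim_Tm^{1/4}$. For small $m$ this strictly improves \eqref{eq:boot1}, which holds at $s_0$. The proposition follows by continuity.
\end{proof}

\section{Global estimates}\label{sec:global}

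For $\mu\ge1$ define
\[
X_k=\|\p_\mu w\|_{H^k}+\|w\|_{H^k}+\mu^{-1}\|w\|_{H^{k+1}},\qquad Y_k=1+[a]_k .
\]
By \eqref{eq:bg} we have $[A]_k\lesssim Y_k$.

\begin{Lemma}\label{lem:energy}
Let $k\ge4$ be even and $k'=\max(k-2,4)$. On any interval $[1,\mu_*)$ on which $[a]_4\le\mu^{1/4}$,
\begin{align}
X_k(\mu)&\lesssim X_k(1)+\int_1^\mu\big(Y_{k'}^2X_k+Y_{k'}Y_kX_{k'}\big)\frac{d\mu'}{\mu'^2},\label{eq:energy}\\
\|j\|_{H^k}+\|\rho\|_{H^k}&\lesssim X_{k'}X_k+\mu^{-1}\big(Y_{k'}X_{k'}X_k+Y_kX_{k'}^2\big).\label{eq:current}
\end{align}
\end{Lemma}

\begin{proof}
The bound \eqref{eq:current} follows from \eqref{eq:w} and the product estimate \eqref{eq:tame}. The factor $\mu^{-1}$ in $j$ accompanies the extra derivative.

For \eqref{eq:energy} let $f=\Lambda^kw$, where $\Lambda^2=1-\Delta$. Then
\[
\p_\mu^2f+f-\mu^{-2}\Delta_Af=\mu^{-2}R,\qquad R=\tfrac34f+[\Lambda^k,V_A]w .
\]
The commutator $[\Lambda^k,A\cdot\nabla]w$ is a sum of contractions of $\nabla^iA\otimes\nabla^lw$ with $i,l\le k$ and $i+l\le k+1$. In each we estimate the factor with fewer derivatives by its $H^{k'}$ norm and the other by its $H^k$ norm, using \eqref{eq:prod}. The terms with $\dv A$ and $|A|^2$ are estimated by \eqref{eq:tame}. Note that $\dv A$ is controlled in $H^k$ by $Y_k$, so no derivative is lost. We obtain
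\[
\|R\|_{L^2}\lesssim Y_{k'}^2X_k+Y_{k'}Y_kX_{k'} .
\]
Put $\mc E^2=\|\p_\mu f\|_{L^2}^2+\|f\|_{L^2}^2+\mu^{-2}\|\nabla_Af\|_{L^2}^2$. Since $\|A\|_{L^\infty}\lesssim\mu^{1/4}$, the quantities $\mc E$ and $X_k$ are comparable. Using $\p_\mu\nabla_Af=\nabla_A\p_\mu f+i\mu^{-1}(\p_sA)f$ we compute
\begin{align*}
\frac{d}{d\mu}\mc E^2&=2\mu^{-2}\Re\lr{R,\p_\mu f}-2\mu^{-3}\|\nabla_Af\|_{L^2}^2+2\mu^{-3}\Re\lr{i(\p_sA)f,\nabla_Af}\\
&\le\mu^{-2}\big(2\|R\|_{L^2}\,\mc E+\|\p_sA\|_{L^\infty}\,\mc E^2\big).
\end{align*}
As $\|\p_sA\|_{L^\infty}\lesssim Y_4$, this proves \eqref{eq:energy}.
\end{proof}

\begin{Proposition}\label{prop:global}
There are $m_0>0$ and $K$, depending only on the data, such that for $0<m\le m_0$ and all $\mu\ge1$
\begin{equation}\label{eq:uniform}
X_4\le K,\qquad [a]_4\le\mu^{1/4}.
\end{equation}
\end{Proposition}

\begin{proof}
Apply Lemma \ref{lem:chi} and Proposition \ref{prop:transition} with $T=1$. Together with \eqref{eq:bg}, they show that for small $m$ we have $X_4\lesssim1$ and $[a]_4\le1/2$ at $\mu=1$. Let $[1,\mu_*)$ be the maximal interval on which $[a]_4<\mu^{1/4}$. There $\mu^{-2}Y_4^2\lesssim\mu^{-3/2}$ is integrable. So \eqref{eq:energy} and Gronwall's inequality give $X_4\le K$, with $K$ depending only on the data. By \eqref{eq:current} and \eqref{eq:j0},
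\begin{equation}\label{eq:jbound}
\|j-j^0\|_{H^4}+\|\rho-\rho^0\|_{H^4}\lesssim1\qquad\text{on }[1,\mu_*).
\end{equation}

Now let $T\ge1$. By Proposition \ref{prop:transition}, if $m$ is small depending on $T$, then $[a]_4\le1/2$ on $[1,T]$, and so $\mu_*>T$. Apply \eqref{eq:lina} starting from $\mu=T$ and use \eqref{eq:jbound}. We get
\[
[a]_4\le C_*(1+\log\mu)^2,\qquad T\le\mu<\mu_*,
\]
where $C_*$ depends neither on $T$ nor on $m$. Choose $T$ so large that $C_*(1+\log\mu)^2\le\frac12\mu^{1/4}$ for $\mu\ge T$, and then choose $m_0$ accordingly. By continuity $\mu_*=\infty$.
\end{proof}

The uniform bound in Theorem \ref{thm:decay} now follows from Sobolev embedding. Indeed $\|\psi\|_{L^\infty}\lesssim1$ for $\mu\le1$ by \eqref{eq:bg} and Section \ref{sec:transition}, and $\|w\|_{L^\infty}\lesssim1$ for $\mu\ge1$ by \eqref{eq:uniform}.

\begin{Proposition}\label{prop:higher}
Let $0<m\le m_0$. For every $k$ and all $\mu\ge1$ we have $X_k\lesssim_m1$ and $Y_k\lesssim_m(1+\log\mu)^2$.
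\end{Proposition}

\begin{proof}
We first show by induction on even $k$ that $M_k=X_k+\mu^{-1/4}Y_k$ is bounded. For $k=4$ this is \eqref{eq:uniform}. Let $k\ge6$ and suppose that $M_{k-2}$ is bounded. Then \eqref{eq:energy} gives
\[
X_k(\mu)\lesssim_m1+\int_1^\mu\mu'^{-3/2}M_k\,d\mu' ,
\]
while \eqref{eq:current} and \eqref{eq:j0} give $\|j-j^0\|_{H^k}+\|\rho-\rho^0\|_{H^k}\lesssim_m M_k+1$. Since $1+\log(\mu/\mu')\lesssim(\mu/\mu')^{1/4}$, it follows from \eqref{eq:lina} that
\[
\mu^{-1/4}Y_k(\mu)\lesssim_m1+\int_1^\mu\mu'^{-5/4}M_k\,d\mu' .
\]
Gronwall's inequality shows that $M_k$ is bounded. The currents are therefore bounded in every $H^k$, and another application of \eqref{eq:lina} gives the bound for $Y_k$.
\end{proof}

\section{Asymptotics of the scalar field}\label{sec:phi}

Let $0<m\le m_0$. For $\mu\ge1$ define
\begin{equation}\label{eq:c}
c_\pm=\tfrac12e^{\mp i\mu}(1\mp i\p_\mu)w .
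\end{equation}
Then $w=c_+e^{i\mu}+c_-e^{-i\mu}$ and $\rho=|c_-|^2-|c_+|^2$, and by \eqref{eq:w}
\begin{equation}\label{eq:ode}
\p_\mu c_\pm=\mp\tfrac i2e^{\mp i\mu}\mu^{-2}\big(\Delta_A+\tfrac34\big)w .
\end{equation}

\begin{Proposition}\label{prop:phi}
The limits $\Phi_\pm=\lim_{\mu\to\infty}c_\pm$ exist in every $H^k$. For all $k$ and $N$,
\begin{equation}\label{eq:cbounds}
|\nabla^kc_\pm|\lesssim_{m,N}e^{-Ny},\qquad
|\nabla^k(c_\pm-\Phi_\pm)|\lesssim_{m,N}\mu^{-1}(1+\log\mu)^4e^{-Ny}.
\end{equation}
Moreover, uniformly in $m$,
\begin{equation}\label{eq:tail}
\|c_\pm(\mu)-\Phi_\pm\|_{L^2}\lesssim\mu^{-1/2}.
\end{equation}
\end{Proposition}

\begin{proof}
By Proposition \ref{prop:higher} and Sobolev embedding, each derivative of $A$ on $\HH$ is $O_m((1+\log\mu)^2)$. So \eqref{eq:ode} gives the pointwise inequality
\begin{equation}\label{eq:odebound}
|\p_\mu\nabla^kc_\pm|\lesssim_m\mu^{-2}(1+\log\mu)^4\sum_{l\le k+2}\big(|\nabla^lc_+|+|\nabla^lc_-|\big).
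\end{equation}
This shows that the limits exist.

The first bound in \eqref{eq:cbounds} holds for $N=0$ and all $k$. Suppose it holds for some $N$ and all $k$. The region $me^y\le1$ is compact, so we may assume $me^y>1$. At such a point $c_\pm$ vanishes for $\mu\le me^y$, since there $u\le1$. Integrating \eqref{eq:odebound} from $\mu=me^y$ gives
\[
|\nabla^kc_\pm|\lesssim_{m,N}e^{-Ny}\int_{me^y}^\infty\mu^{-3/2}d\mu\lesssim_me^{-(N+1/2)y}.
\]
Thus the first bound holds for every $N$. The second follows by integrating \eqref{eq:odebound} from infinity. Finally \eqref{eq:ode} and \eqref{eq:uniform} give $\|\p_\mu c_\pm\|_{L^2}\lesssim\mu^{-2}Y_4^2X_4\lesssim\mu^{-3/2}$, which implies \eqref{eq:tail}.
\end{proof}

Recall that $\phi=m^{-1/2}\tau^{-3/2}w$ and $t=\tau\cosh y$. For $u\ge1$ the quantity $e^{-2y}$ is comparable to $(1+|t-r|)/t$. The part of the support of $\phi$ in $\{t\ge2,\ \tau\le1/m\}$ is compact. Hence \eqref{eq:cbounds} proves the bound for $\phi$ in \eqref{eq:decay}, as well as \eqref{eq:asphi}. By Gauss' law $\int_\HH\rho=\mathbf q$ on every slice, and letting $\mu\to\infty$ gives $\int_\HH(|\Phi_-|^2-|\Phi_+|^2)=\mathbf q$.

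\section{Asymptotics of the Maxwell field}\label{sec:F}

Let $\mc S(s)$ be the solution operator of $\p_sE=-\delta B$, $\p_sB=dE$. It is uniformly bounded on each $H^k$, preserves $\dv E$ and $dB$, and fixes pairs of the form $(dU,0)$, see Lemma \ref{lem:maxwell}. At $s=s_0$ the pair $(E,B)$ belongs to every $H^k$, because it is smooth and equals the Coulomb field for $y\ge s_0$. By \eqref{eq:conf},
\begin{equation}\label{eq:duhamel}
\p_s\big(\mc S(-s)(E,B)\big)=\mc S(-s)(j,0).
\end{equation}
By \eqref{eq:w}, \eqref{eq:cbounds} and Proposition \ref{prop:higher}, for all $k,N$ and $\mu\ge1$,
\begin{equation}\label{eq:jdecay}
|\nabla^kj|\lesssim_{m,N}\mu^{-1}(1+\log\mu)^2e^{-Ny}.
\end{equation}

\begin{proof}[Proof of \eqref{eq:asF}]
By \eqref{eq:duhamel} and \eqref{eq:jdecay}, $\mc S(-s)(E,B)$ converges in every $H^k$ to a limit $(E_\infty,B_\infty)$, at the rate $\tau^{-1}(\log\tau)^2$. We have $dB_\infty=0$ and
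\[
\dv E_\infty=\lim_{s\to\infty}\rho=|\Phi_-|^2-|\Phi_+|^2=\Delta U .
\]
Here $U$ exists, is unique and belongs to every $H^k$, since $-\Delta\ge1$ on $L^2(\HH)$. Therefore
\[
(E^\rad,B^\rad)=\mc S(s)(E_\infty-dU,\ B_\infty)
\]
solves the source free Maxwell equations, and \eqref{eq:asF} holds.
\end{proof}

For $m=0$ the same argument applies, with \eqref{eq:j0} in place of \eqref{eq:jdecay}. It gives a limit $(E^0_\infty,B^0_\infty)$ with $\dv E^0_\infty=0$, and $(E_0^\rad,B_0^\rad)=\mc S(s)(E^0_\infty,B^0_\infty)$.

\begin{proof}[Proof of the bound for $F$ in \eqref{eq:decay}]
The rotations $\Omega$ about the point $y=0$ are Killing fields of $\HH$, so their Lie derivatives $\mc L_\Omega$ commute with Maxwell's equations. They annihilate the Coulomb field. As $|\nabla^k\Omega|\lesssim e^y$, \eqref{eq:jdecay} shows that $\|\mc L_\Omega^Ij\|_{H^1}$ is integrable in $s$ for $|I|\le2$. By \eqref{eq:duhamel}, $\mc L_\Omega^I(E,B)$ is then bounded in $H^1$. For $y\ge1$, Sobolev's inequality on $\mathbb S^2$ and the trace inequality on $[y,y+1]$ give
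\[
|(E,B)|^2\lesssim\sum_{|I|\le2}\int_{\mathbb S^2}|\mc L^I_\Omega(E,B)|^2d\omega\lesssim e^{-2y}\sum_{|I|\le2}\|\mc L_\Omega^I(E,B)\|_{H^1}^2\lesssim_me^{-2y}.
\]
For $y\le1$ the same bound follows from the $H^2$ bound.

In an orthonormal frame adapted to the hyperboloids the components of $F$ are those of $\tau^{-2}(E,B)$. This frame is obtained from the Cartesian one by a rotation and a boost of rapidity $y$. The boost changes the size of a two-form by a factor $O(e^y)$. Thus $|F_{\alpha\beta}|\lesssim_m\tau^{-2}$ for $\tau\ge2$, which is the required bound where $u\ge1$. The rest of the region $t\ge2$ consists of a compact set and the Coulomb region.
\end{proof}

This completes the proofs of Theorems \ref{thm:decay} and \ref{thm:asymp}.

\section{The massless limit}\label{sec:limit}

We first solve \eqref{eq:g} with $\Psi$ as incoming data. By Proposition \ref{prop:massless}, $\Psi$ is a Schwartz function of $\log u$. So we may write
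\[
\Psi(u,\omega)=\int_\RR\beta(\kappa,\omega)\,u^{i\kappa}\,d\kappa,
\]
with $\beta$ Schwartz in $\kappa$ and smooth in $\omega$. Let $z=y+\log m$, so that $u=\mu e^{-z}$ and $\lambda=e^z/2$. Define
\[
g(\mu,z,\omega)=\int_\RR\beta(\kappa,\omega)\,b_\kappa(\mu)\,e^{-i\kappa z}d\kappa,\qquad
b_\kappa(\mu)=2^{i\kappa}\Gamma(1+i\kappa)J_{i\kappa}(\mu),
\]
where $J_{i\kappa}$ is the Bessel function, and put $\gamma=g-\Psi(u,\omega)$. As functions of $(\mu,z,\omega)\in(0,\infty)\times\RR\times\mathbb S^2$, neither $g$ nor $\gamma$ depends on $m$. In analogy with \eqref{eq:c} let
\[
g_\pm=\tfrac12e^{\mp i\mu}(1\mp i\p_\mu)(\mu^{1/2}g).
\]

\begin{Lemma}\label{lem:bessel}
We have $-\p_s^2\gamma+\p_z^2\gamma=\mu^2(\Psi+\gamma)$. For $\mu\le T$, the function $\gamma$ and all its derivatives in $s,z,\omega$ are $O_T(\mu^2)$ in $L^2(dz\,d\omega)$. As $\mu\to\infty$,
\begin{equation}\label{eq:glimit}
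g_\pm\longrightarrow g_\pm^\infty=(2\pi)^{-1/2}e^{\pm i\pi/4}\,\lambda\,\widehat\Psi(\pm\lambda,\omega)\qquad\text{in }L^2(dz\,d\omega).
\end{equation}
\end{Lemma}

\begin{proof}
Bessel's equation reads $(\mu\p_\mu)^2b_\kappa+(\kappa^2+\mu^2)b_\kappa=0$. So $g$ solves \eqref{eq:g}, which gives the equation for $\gamma$. The power series
\[
b_\kappa(\mu)=\mu^{i\kappa}\sum_{n\ge0}\frac{(-\mu^2/4)^n}{n!\,(1+i\kappa)\cdots(n+i\kappa)}
\]
shows that $|(\mu\p_\mu)^l(b_\kappa-\mu^{i\kappa})|\lesssim_T(1+|\kappa|)^l\mu^2$. The bounds for $\gamma$ follow by Plancherel's theorem.

The function $v=\mu^{1/2}b_\kappa$ solves $v''+\big(1+(\kappa^2+\frac14)\mu^{-2}\big)v=0$. Hence $|v'|^2+\big(1+(\kappa^2+\frac14)\mu^{-2}\big)|v|^2$ is nonincreasing, and $|v|+|v'|\lesssim1+|\kappa|$ for $\mu\ge1$. For fixed $\kappa$ the classical asymptotics of $J_{i\kappa}$ and its derivative \cite[Chapter VII]{W44} give
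\[
\tfrac12e^{\mp i\mu}(v\mp iv')\longrightarrow(2\pi)^{-1/2}e^{\mp i\pi/4}\,2^{i\kappa}\Gamma(1+i\kappa)e^{\pm\pi\kappa/2}.
\]
By dominated convergence and Plancherel's theorem, $g_\pm$ converges in $L^2$ to
\begin{equation}\label{eq:mellin}
(2\pi)^{-1/2}e^{\mp i\pi/4}\int_\RR\beta(\kappa,\omega)\,\Gamma(1+i\kappa)\,e^{\pm\pi\kappa/2}\lambda^{-i\kappa}d\kappa .
\end{equation}
On the other hand, for $\varepsilon,\lambda>0$,
\[
\int_0^\infty e^{-(\varepsilon\pm i\lambda)u}\Psi(u,\omega)\,du=\int_\RR\beta(\kappa,\omega)\,\Gamma(1+i\kappa)(\varepsilon\pm i\lambda)^{-1-i\kappa}d\kappa .
\]
We let $\varepsilon\to0$. On the left one integration by parts justifies the limit, since $\Psi=O(u^{-1})$ and $\p_u\Psi=O(u^{-2})$. On the right we use $|\Gamma(1+i\kappa)|e^{\pi|\kappa|/2}\lesssim(1+|\kappa|)^{1/2}$. As $(\pm i\lambda)^{-1-i\kappa}=\mp i\,e^{\pm\pi\kappa/2}\lambda^{-1-i\kappa}$, we find that \eqref{eq:mellin} equals $g^\infty_\pm$.
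\end{proof}

Let $L^2_+$ denote $L^2(dy\,d\omega)$ on $y\ge0$. Multiplication by $\sinh y$ is an isometry from $L^2(\HH)$ to $L^2_+$.

\begin{Lemma}\label{lem:compare}
Fix $T\ge1$. At $\mu=T$ we have $\|\p_s^i(\psi\sinh y-g)\|_{L^2_+}\to0$ as $m\to0$, for $i=0,1$.
\end{Lemma}

\begin{proof}
Let $\eta(y)$ be smooth, with $\eta=0$ for $y\le1$ and $\eta=1$ for $y\ge2$, and put $\tilde\chi=\eta\gamma/\sinh y$. For any $f$,
\[
P\Big(\frac f{\sinh y}\Big)=\frac1{\sinh y}\Big(-\p_s^2f+\p_y^2f+\frac{\Delta_\omega f}{\sinh^2y}\Big).
\]
So by \eqref{eq:chi} and Lemma \ref{lem:bessel},
\[
P(\chi-\tilde\chi)=\mu^2(\chi-\tilde\chi)+R_m,\qquad
R_m=\mu^2\Big(\psi^0-\frac{\eta\Psi}{\sinh y}\Big)-\frac1{\sinh y}\Big(2\eta'\p_z\gamma+\eta''\gamma+\frac{\eta\,\Delta_\omega\gamma}{\sinh^2y}\Big).
\]
The first term of $R_m$ is $O(\mu^2e^{-s})=O(m\mu)$ in $L^2(\HH)$, by \eqref{eq:radfield} and $\Psi=O(1/u)$. The norm of the second is at most
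\[
C\,\big\|\min(1,m^2e^{-2z})\big(|\gamma|+|\p_z\gamma|+|\Delta_\omega\gamma|\big)\big\|_{L^2(dz\,d\omega)} .
\]
Thus $\|R_m\|_{L^2}\lesssim_T\mu^2$, and $\|R_m\|_{L^2}\to0$ as $m\to0$ for each fixed $\mu$. Also $\|\chi-\tilde\chi\|_{(0)}\lesssim m^2$ at $s=s_0$. By \eqref{eq:lin}, \eqref{eq:weight} and Gronwall's inequality, at $\mu=T$
\[
\|\chi-\tilde\chi\|_{(0)}\lesssim_Tm^{3/2}+\int_{2m}^T\mu^{-3/2}\|R_m\|_{L^2}\,d\mu ,
\]
which tends to zero by dominated convergence. Now write
\[
\psi\sinh y-g=(\psi^0\sinh y-\Psi)+(\chi-\tilde\chi)\sinh y+\nu\sinh y-(1-\eta)\gamma .
\]
At $\mu=T$ each term tends to zero in $L^2_+$, together with its $s$ derivative. For the first we use \eqref{eq:radfield}, and for the third Proposition \ref{prop:transition}. The last is supported in $z\le2+\log m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
By Lemma \ref{lem:compare}, $\|c_\pm(T)\sinh y-g_\pm(T)\|_{L^2_+}\to0$ for each fixed $T$. With the uniform estimate \eqref{eq:tail} this gives
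\[
\limsup_{m\to0}\|\Phi_\pm\sinh y-g_\pm^\infty\|_{L^2_+}\le CT^{-1/2}+\|g_\pm(T)-g_\pm^\infty\|_{L^2(dz\,d\omega)} .
\]
Letting $T\to\infty$ and using \eqref{eq:glimit} proves \eqref{eq:limit}.

For the Maxwell field, \eqref{eq:w} and \eqref{eq:uniform} give $\|j\|_{H^3}\lesssim\mu^{-1}Y_4X_4^2\lesssim\mu^{-3/4}$ for $\mu\ge1$, uniformly in $m$. At $\mu=T$ the difference $(E-E^0,B-B^0)=(\p_sa,da)$ is $O_T(m^{1/4})$ in $H^3$, by Proposition \ref{prop:transition}. Integrate \eqref{eq:duhamel} from $\mu=T$ for both solutions, using \eqref{eq:j0}. We get
\[
\|E_\infty-E^0_\infty\|_{H^3}+\|B_\infty-B^0_\infty\|_{H^3}\le C_Tm^{1/4}+CT^{-3/4}+Cm .
\]
Since $T$ is arbitrary, the left side tends to zero. As $\Delta U=\dv(E_\infty-E_\infty^0)$, also $\|U\|_{H^4}\to0$. This proves \eqref{eq:limitF}.
\end{proof}

\section{Appendix: Linear estimates on hyperbolic space}\label{sec:appendix}

The isometries of $\HH$ act transitively, and $\HH$ is covered by unit balls with bounded overlap. So the Euclidean inequalities on a ball give, for tensor fields on $\HH$,
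\begin{gather}
\|f\|_{W^{k,\infty}}\lesssim\|f\|_{H^{k+2}},\qquad \|f\|_{W^{4,\infty}}\lesssim\|f\|_{L^\infty}^{1/2}\|f\|_{W^{8,\infty}}^{1/2},\label{eq:sob}\\
\|f\otimes g\|_{L^2}\lesssim\|f\|_{H^i}\|g\|_{H^l},\qquad i,l\ge0,\quad i+l\ge2 .\label{eq:prod}
\end{gather}
With Leibniz' rule, \eqref{eq:prod} implies for $k\ge4$ and $k'=\max(k-2,4)$ that
\begin{equation}\label{eq:tame}
\|f\otimes g\|_{H^k}\lesssim\|f\|_{H^k}\|g\|_{H^{k'}}+\|f\|_{H^{k'}}\|g\|_{H^k}.
\end{equation}
We also use $\|f\otimes g\|_{H^k}\lesssim\|f\|_{W^{k,\infty}}\|g\|_{H^k}$. On forms let $\Lambda^2=1+d\delta+\delta d$, which is $1-\Delta$ on functions. By elliptic regularity $\|\Lambda^kf\|_{L^2}$ is equivalent to $\|f\|_{H^k}$.

\begin{Lemma}\label{lem:scalar}
For $k\ge0$ and $s\ge s_1$,
\begin{equation}\label{eq:lin}
\|f(s)\|_{(k)}\lesssim(1+s-s_1)\|f(s_1)\|_{(k)}+\int_{s_1}^s(1+s-s')\|Pf(s')\|_{H^k}\,ds' .
\end{equation}
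If $f=\p_sf=0$ at $s=s_1$, then
\begin{equation}\label{eq:kirch}
\|f(s)\|_{L^\infty}\le\int_{s_1}^s\sinh(s-s')\,\|Pf(s')\|_{L^\infty}\,ds' .
\end{equation}
\end{Lemma}

\begin{proof}
The operator $L=-\Delta-1$ is nonnegative on $L^2(\HH)$, and $P=-\p_s^2-L$. The bound \eqref{eq:lin} follows from Duhamel's formula and the spectral theorem, because $\sqrt{2+\ell^2}\,|\sin(s\ell)|/\ell\lesssim1+s$ for $\ell>0$ and $s\ge0$. By Kirchhoff's formula on $\HH$ (see for instance \cite{T01}), the operator $\sin(s\sqrt L)/\sqrt L$ is $\sinh s$ times the mean over spheres of radius $s$. This gives \eqref{eq:kirch}.
\end{proof}

\begin{Lemma}\label{lem:maxwell}
The group $\mc S(s)$ is uniformly bounded on each $H^k$, preserves $\dv E$ and $dB$, and fixes the pairs $(dU,0)$. If $\p_s^2a+\delta da=G$ and $\p_s\dv a=\varrho$, then
\begin{equation}\label{eq:lina}
[a(s)]_k\lesssim(1+s-s_1)[a(s_1)]_k+\int_{s_1}^s(1+s-s')\big(\|G\|_{H^k}+\|\varrho\|_{H^k}\big)\,ds' .
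\end{equation}
\end{Lemma}

\begin{proof}
The generator $(E,B)\mapsto(-\delta B,dE)$ is skew adjoint on $L^2$ and commutes with $\Lambda$. Together with $d^2=\delta^2=0$ this gives the first assertions. The pair $(\p_sa,da)$ solves Maxwell's evolution equations with source $G$. So its $H^k$ norm is bounded by its initial norm and $\int\|G\|_{H^k}ds'$. One more integration in $s$ bounds $\|a\|_{H^k}$, and $\|\dv a\|_{H^k}$ is bounded by integrating $\varrho$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CKL19} T. Candy, C. Kauffman and H. Lindblad, {\it Asymptotic behavior of the Maxwell-Klein-Gordon system}, Comm. Math. Phys. {\bf 367} (2019), 683--716.

\bibitem{C25} X. Chen, {\it Asymptotics and scattering for massive Maxwell-Klein-Gordon equations}, Comm. Math. Phys. (2025).

\bibitem{CC81} Y. Choquet-Bruhat and D. Christodoulou, {\it Existence of global solutions of the Yang-Mills, Higgs and spinor field equations in $3+1$ dimensions}, Ann. Sci. \'Ecole Norm. Sup. {\bf 14} (1981), 481--506.

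\bibitem{C86} D. Christodoulou, {\it Global solutions of nonlinear hyperbolic equations for small initial data}, Comm. Pure Appl. Math. {\bf 39} (1986), 267--282.

\bibitem{C80} C. Cronstr\"om, {\it A simple and complete Lorentz-covariant gauge condition}, Phys. Lett. B {\bf 90} (1980), 267--269.

\bibitem{D23} S. Dong, {\it The zero mass problem for Klein-Gordon equations}, Commun. Contemp. Math. {\bf 25} (2023).

\bibitem{EM82a} D. Eardley and V. Moncrief, {\it The global existence of Yang-Mills-Higgs fields in $4$-dimensional Minkowski space. I. Local existence and smoothness properties}, Comm. Math. Phys. {\bf 83} (1982), 171--191.

\bibitem{EM82b} D. Eardley and V. Moncrief, {\it The global existence of Yang-Mills-Higgs fields in $4$-dimensional Minkowski space. II. Completion of proof}, Comm. Math. Phys. {\bf 83} (1982), 193--212.

\bibitem{FWY21} A. Fang, Q. Wang and S. Yang, {\it Global solution for massive Maxwell-Klein-Gordon equations with large Maxwell field}, Ann. PDE {\bf 7} (2021).

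\bibitem{H21} L. He, {\it Scattering from infinity of the Maxwell-Klein-Gordon equations in Lorenz gauge}, Comm. Math. Phys. {\bf 386} (2021).

\bibitem{K85} S. Klainerman, {\it Global existence of small amplitude solutions to nonlinear Klein-Gordon equations in four space-time dimensions}, Comm. Pure Appl. Math. {\bf 38} (1985), 631--641.

\bibitem{KWY20} S. Klainerman, Q. Wang and S. Yang, {\it Global solution for massive Maxwell-Klein-Gordon equations}, Comm. Pure Appl. Math. {\bf 73} (2020), 63--109.

\bibitem{LS06} H. Lindblad and J. Sterbenz, {\it Global stability for charged-scalar fields on Minkowski space}, Int. Math. Res. Pap. (2006).

\bibitem{P99} M. Psarelli, {\it Asymptotic behavior of the solutions of Maxwell-Klein-Gordon field equations in $4$-dimensional Minkowski space}, Comm. Partial Differential Equations {\bf 24} (1999), 223--272.

\bibitem{T01} D. Tataru, {\it Strichartz estimates in the hyperbolic space and global existence for the semilinear wave equation}, Trans. Amer. Math. Soc. {\bf 353} (2001), 795--807.

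\bibitem{W44} G. N. Watson, {\it A treatise on the theory of Bessel functions}, second edition, Cambridge University Press (1944).

\bibitem{WYY22} D. Wei, S. Yang and P. Yu, {\it On the global dynamics of Yang-Mills-Higgs equations}, arXiv:2203.12143.

\bibitem{YY19} S. Yang and P. Yu, {\it On global dynamics of the Maxwell-Klein-Gordon equations}, arXiv:1804.00078.

\end{thebibliography}
\end{document}
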